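# Quantum Weak Coin Flipping with One Short Quantum Message

Claude

*Autonomous unpublished manuscript*

## Abstract

In weak coin flipping, two distrustful players who prefer opposite outcomes generate a shared random bit. The bias $\epsilon$ is the largest advantage over $1/2$ that a cheater can gain. Mochon proved that quantum protocols with arbitrarily small bias exist, and Arora, Roland and Weis showed how to construct them. The most economical protocol known transmits $\exp(\Theta(1/\sqrt\epsilon))$ qubits. We give a protocol that transmits only $O(1/\sqrt\epsilon)$ qubits, in a single message, after which all communication is classical. Its states and measurements are given in closed form, and its analysis needs no point games. We also prove that $\Omega(1/\sqrt\epsilon)$ qubits are necessary, however much classical communication is allowed.

## 1 Introduction

Alice and Bob want to toss a coin over a communication channel. Alice wins on outcome $0$ and Bob on outcome $1$, and neither trusts the other. Write $P_A^*$ for the largest probability with which a cheating Alice can make an honest Bob output $0$, and define $P_B^*$ symmetrically. The bias of such a weak coin flipping (WCF) protocol is $\max(P_A^*,P_B^*)-\frac12$. Every classical protocol has bias $\frac12$, whereas quantum protocols can have any positive bias. We determine, up to a constant factor, how many qubits must be sent to achieve this.

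### 1.1 State of the Art | Point Games and Their Cost

Spekkens and Rudolph [SR02] reached bias $1/\sqrt2-1/2$, and Mochon [Moc05] approached $1/6$. Using Kitaev's point games, Mochon [Moc07] then proved that the bias can be made arbitrarily small. Aharonov et al. [ACG+16] simplified his proof and bounded the resources it needs. These arguments did not exhibit the players' unitaries. Arora, Roland and Weis [ARW19] found them analytically for bias $1/10$, and by a numerical algorithm for every bias. Analytic expressions for all of Mochon's games followed in [ARV21, ARVW25].

Miller [Mil20] proved that bias $\epsilon$ requires $\exp(\Omega(1/\sqrt\epsilon))$ messages. Qiu and Gu [QG26] recently matched this bound with a new family of point games.

| Protocol | Messages | Qubits sent | Qubits stored |
|---|---|---|---|
| Mochon's games [Moc07, ACG+16] | $(1/\epsilon)^{O(1/\epsilon)}$ | $(1/\epsilon)^{O(1/\epsilon)}$ | $O(\log(1/\epsilon))$ |
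| Qiu and Gu [QG26] | $\exp(O(1/\sqrt\epsilon))$ | $\exp(O(1/\sqrt\epsilon))$ | $O(\log(1/\epsilon))$ |
| This work | $\exp(O(1/\sqrt\epsilon))$ | $O(1/\sqrt\epsilon)$ | $O(1/\sqrt\epsilon)$ |

To our knowledge, every earlier protocol with vanishing bias is compiled from a point game, and each move of the game costs a quantum message. Teleportation can shift these messages to the start of the protocol, but it does not reduce the number of qubits. Miller's theorem, however, does not require the messages to be quantum. We show that all but one of them can be single classical bits.

### 1.2 The Race | First Contribution

**Theorem 1 (Protocol).** For every $\epsilon\in(0,\frac12)$ there is an explicit WCF protocol with bias at most $\epsilon$ whose only quantum message is the first. This message consists of
$$\frac{\pi^2}{\ln 2\,\sqrt{8\epsilon}}+O\Big(\log\frac1\epsilon\Big)$$
qubits. It is followed by $O(\epsilon^{-3}e^{\pi^2/\sqrt{8\epsilon}})$ classical bits.

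Alice sends half of an entangled state, and both players apply a Fourier transform. Each now holds a register with $n$ positions. For $t=0,1,2,\dots$ they take turns to test whether their own register is at position $t$, announcing "boom" if it is and "dip" if not. The first boom claims victory. It also leaves the opponent's register in a known pure state, which the opponent checks locally.

A cheating Alice may send any state she likes. However, Bob's Fourier transform places it in the span of the positive frequencies. Since she hears only "dip" while the race lasts, her best strategy is to choose a time and aim at the corresponding test vector. She then wins with probability equal to the weight of that vector on the positive frequencies. A real vector has a symmetric spectrum, so about half of its weight lies there.

We therefore need a function with positive frequencies only, whose right half is nearly real up to a global phase. The function $(x+i0)^{-1/2}$ has exactly this property. It cannot be normalised, because it has equal weight on every length scale. Tapering it smoothly over $L\approx\ln n$ scales costs a bias of order $1/L^2$.

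The dip/boom format is taken from Mochon's protocol of bias $1/6$ [Moc05, Moc07], and verification by the loser appears in [SR02, Moc05]. The new ingredients are the shared state and the restriction to positive frequencies.

### 1.3 A Matching Lower Bound | Second Contribution

**Theorem 2 (Lower bound).** There are constants $c,\epsilon_0>0$ such that, for $0<\epsilon<\epsilon_0$, every WCF protocol with bias at most $\epsilon$ transmits at least $c/\sqrt\epsilon$ qubits. This holds whatever the number and length of its classical messages.

The quantum communication complexity of WCF is thus $\Theta(1/\sqrt\epsilon)$.

Our proof builds on Miller's. From a protocol with small bias, he extracts an analytic function that varies sharply along the real axis. Such a function must be very large somewhere in the complex plane, and he bounds its size by the number of messages. We regularise the function so that its size is instead polynomial in $1/\epsilon$ and in the dimension of the shared entangled state.

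Section 2 fixes the model and recalls two standard facts. Part I proves Theorem 1 and Part II proves Theorem 2. The parts can be read independently. Paragraphs in italics give motivation and are not used in the proofs.

## 2 Prior Art

### 2.1 WCF protocols

We use the standard model [Moc07, ACG+16], except that we distinguish classical messages from quantum ones.

**Definition 3 (WCF protocol).** The players start in a product state and have finite-dimensional private registers. They exchange finitely many messages, each a classical string of bounded length or a register of qubits, and apply local operations in between. The sender and size of a message may depend on the earlier classical messages. At the end each player outputs a bit. When both are honest, the two bits are equal and uniformly distributed. A cheater may use arbitrary local operations and ancillas.

The protocol has *bias at most* $\epsilon$ if $P_A^*,P_B^*\le\frac12+\epsilon$. It *transmits* $Q$ qubits if $Q$ is the maximum, over classical transcripts, of the total number of qubits sent.

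### 2.2 Two tools

For matrices $A>0$ and $B\ge0$, the *parallel sum* is $A:B=A-A(A+B)^{-1}A$.

**Fact 4 (Anderson and Duffin [AD69]).** For every vector $v$,
$$\langle v,(A:B)v\rangle=\min_y\ \langle v-y,A(v-y)\rangle+\langle y,By\rangle ,$$
and the minimum is attained at $y=(A+B)^{-1}Av$.

It follows that $A:B$ is monotone in both arguments, that $0\le A:B\le A$ and $A:B\le B$, and that
$$\sum_j (A_j:B_j)\le\Big(\sum_jA_j\Big):\Big(\sum_jB_j\Big).\tag{1}$$
Keeping the minimiser for $A:B$ also gives, for any $E\ge0$,
$$A:(B+E)\le A:B+CEC^\dagger,\qquad C=A(A+B)^{-1}.\tag{2}$$

**Fact 5 (Hadamard's three-lines theorem).** Let $g$ be bounded and continuous on the strip $0\le\operatorname{Im}\zeta\le\pi/2$ and analytic inside it. If $|g|\le M_0$ on the lower edge and $|g|\le M_1$ on the upper edge, then $|g(\zeta)|\le M_0^{1-u}M_1^{u}$, where $u=\frac2\pi\operatorname{Im}\zeta$.

# Part I. The Protocol

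## 3 The Race

### 3.1 Description

Fix a sufficiently large real number $L$. All constants implied by $O(\cdot)$ are absolute. Set
$$\eta=L^{-3},\qquad w=\lceil e^L/\eta\rceil .$$
Let $n$ be the least power of two with $n\ge w/\eta$, and let $q=\log_2n-1$. Thus $n=O(L^6e^L)$. Define
$$f(l)=\begin{cases}L^{-1/2}\cos\dfrac{\pi l}{2L}&|l|\le L\\0&|l|>L,\end{cases}\qquad\qquad a(\theta)=\frac{f(\ln\tan(\theta/2))}{\sqrt{\sin\theta}}\quad(0<\theta<\pi),$$
and put $a(\theta)=0$ for all other real $\theta$. The function $a$ is Lipschitz and vanishes near $0$ and $\pi$.

Let $\theta_j=2\pi j/n$ and $|e_j\rangle=n^{-1/2}\sum_{s=0}^{n-1}e^{i\theta_js}|s\rangle$. Let $P$ be the projector onto $V=\operatorname{span}\{|e_j\rangle:0\le j<n/2\}$. A bar denotes complex conjugation in the basis $\{|s\rangle\}$. The shared state is
$$|\psi\rangle=N\sum_{0\le j<n/2}a(\theta_j)\,e^{i\theta_j/2}\,|\bar e_j\rangle_A|e_j\rangle_B=\sum_{r,s=0}^{n-1}\psi(r,s)|r\rangle_A|s\rangle_B ,$$
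where $N>0$ normalises it. Its Schmidt coefficients behave like $j^{-1/2}$ across many scales, as do those of the embezzling states of van Dam and Hayden [vDH03].

The *test vectors* are
$$|u_r\rangle=\sum_{s\ge r}\psi(r,s)|s\rangle,\qquad |v_s\rangle=\sum_{r>s}\psi(r,s)|r\rangle .$$
We write $\hat u_r,\hat v_s$ for their normalisations, leaving a zero vector unchanged. The *interior* times are $J=\{w,\dots,n-w-1\}$.

**Definition 6 (The race).**

1. Alice prepares the $2q$-qubit state $N\sum_{j<n/2}a(\theta_j)e^{i\theta_j/2}|j\rangle|j\rangle$ and sends the second $q$ qubits to Bob.
2. Each player adds a most significant qubit in the state $|0\rangle$. Bob applies the Fourier transform $|j\rangle\mapsto|e_j\rangle$. Alice applies its inverse $|j\rangle\mapsto|\bar e_j\rangle$.
3. For $t=0,\dots,n-1$, first Alice and then Bob measures their own register with $\{|t\rangle\langle t|,\ \mathbb I-|t\rangle\langle t|\}$. The player announces "boom" on the first outcome and "dip" on the second. The first boom ends this step.
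4. The outputs are determined as follows.
   - If Bob boomed at time $s$, he outputs $1$. Alice outputs $1$ if her register passes the test $|\hat v_s\rangle\langle\hat v_s|$, and $0$ otherwise.
   - If Alice boomed at time $r\in J$, she outputs $0$. Bob outputs $0$ if his register passes the test $|\hat u_r\rangle\langle\hat u_r|$, and $1$ otherwise.
   - If Alice boomed at time $r\notin J$, both output $1$.

An honest player booms by time $n-1$, so the race always ends. In an honest run, Alice's boom at time $r$ leaves Bob's register in the state $\hat u_r$, and Bob's boom at time $s$ leaves Alice's in the state $\hat v_s$. Honest players therefore always agree, and Alice wins with probability
$$p=\sum_{r\in J}\|u_r\|^2 .$$
In Section 4.3 we add one classical bit to make the coin exactly fair.

### 3.2 Cheating strategies

*While the race lasts, a cheater always hears the same announcements. An entire interactive attack thus amounts to one measurement, which selects the time of the boom.*

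Let $\rho=\operatorname{Tr}_B|\psi\rangle\langle\psi|$. It is supported on $\bar V$.

**Lemma 7.** In the race, $P_A^*\le\max_{r\in J}\|P\hat u_r\|^2$. For every strategy of Bob there are $\rho_s\ge0$ with $\sum_s\rho_s\le\rho$ such that Alice outputs $1$ with probability at most
$$\sum_{r\notin J}\langle r|\rho|r\rangle+\sum_s\langle\hat v_s|\rho_s|\hat v_s\rangle .\tag{3}$$

*Proof.* Let Alice cheat. After step 2, her private register and Bob's register are in some state $\omega$, whose marginal on Bob's side is supported on $V$. Compose her operations along the transcript in which Bob always dips. This gives effects $F_r\ge0$ on her register, with $\sum_rF_r\le\mathbb I$, where $F_r$ corresponds to a first boom at time $r$.

Bob's dips before that time project his register onto the positions $s\ge r$, and this projection fixes $\hat u_r$. His operations commute with hers. Hence he outputs $0$ with probability
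$$\sum_{r\in J}\langle\hat u_r|\omega_r|\hat u_r\rangle,\qquad\omega_r=\operatorname{Tr}_A[(F_r\otimes\mathbb I)\omega].$$
Each $\omega_r$ is positive and supported on $V$, and $\sum_r\operatorname{Tr}\omega_r\le1$. The first claim follows.

If Bob cheats, the same argument with $\omega=|\psi\rangle\langle\psi|$ gives the operators $\rho_s$ and the second sum in (3). The only other way for Alice to output $1$ is to boom at a time $r\notin J$. Bob can affect this only by ending the race earlier, so it has probability at most $\langle r|\rho|r\rangle$. ∎

## 4 Bias of the Race

### 4.1 The infinite line

Let $x$ range over $\mathbb Z+\frac12$. The Fourier transform
$$\mathcal Fg(\theta)=(2\pi)^{-1/2}\sum_xg(x)e^{-i\theta x}$$
is a unitary map from $\ell^2(\mathbb Z+\frac12)$ to $L^2(-\pi,\pi)$. Define $k$ by $\mathcal Fk=a$. Let $\Pi$ be the projector onto the sequences whose transform vanishes on $(-\pi,0)$. Let $g_+$ denote $g$ with its values at negative $x$ set to zero.

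We use the substitution $l=\ln\tan(\theta/2)$, for which
$$\sin\theta=1/\cosh l,\qquad d\theta=\sin\theta\,dl .$$
It turns the singular integral below into a convolution, as in the classical diagonalisation of the finite Hilbert transform [KP59].

**Lemma 8.** The sequence $k$ satisfies

1. $\|k\|=1$, $\ k(-x)=\overline{k(x)}$ and $\|k_+\|^2=\frac12$;
2. $\sum_xx^2|k(x)|^2\le e^{2L}$;
3. $\|\Pi k_+\|^2/\|k_+\|^2\le\frac12+\frac{\pi^4}{8L^2}$.

*Proof.* Note that $\|f\|_2=1$ and $\|f'\|_2=\pi/(2L)$.

(1) The substitution gives $\int a^2d\theta=\int f^2dl=1$. The other two claims hold because $a$ is real.

(2) Since $a=f\sqrt{\cosh l}$, we have $da/d\theta=(\cosh l)^{3/2}(f'+\frac12f\tanh l)$. Therefore
$$\sum_xx^2|k(x)|^2=\int|a'|^2d\theta\le\cosh^2L\,\Big(\frac\pi{2L}+\frac12\Big)^2\le e^{2L}.$$
In particular, $k$ is absolutely summable.

(3) Let $\sigma(x)$ be the sign of $x$, so that $k_+=\frac12(k+\sigma k)$. We have $\Pi k=k$, and $\langle k,\sigma k\rangle=0$ by part 1. Hence
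$$\frac{\|\Pi k_+\|^2}{\|k_+\|^2}=\frac12+\frac12\|\Pi\sigma k\|^2.\tag{4}$$
For $\frac12\le\xi<1$, summing a geometric series gives
$$\sum_x\sigma(x)\xi^{|x|}e^{i\varphi x}=\frac{2i\sqrt\xi\,(1+\xi)\sin(\varphi/2)}{(1-\xi)^2+4\xi\sin^2(\varphi/2)} .$$
This kernel is odd in $\varphi$. On $(-\pi,\pi)$ it is $O(1/|\varphi|)$, uniformly in $\xi$, and it tends to $i/\sin(\varphi/2)$ as $\xi\to1$. As $a$ is Lipschitz, dominated convergence gives
$$\mathcal F(\sigma k)(\theta)=\frac i{2\pi}\,\mathrm{p.v.}\!\int_0^\pi\frac{a(\theta')}{\sin\frac{\theta'-\theta}2}\,d\theta'\qquad(0<\theta<\pi).$$
Under the substitution,
$$\frac{\sqrt{\sin\theta\sin\theta'}}{\sin\frac{\theta'-\theta}2}=\frac1{\sinh\frac{l'-l}2},$$
and so
$$\sqrt{\sin\theta}\;\mathcal F(\sigma k)(\theta)=\frac i{2\pi}\int_0^\infty\frac{f(l+y)-f(l-y)}{\sinh(y/2)}\,dy .$$
The $L^2(dl)$ norm of the left side is $\|\Pi\sigma k\|$. On the right we use Minkowski's inequality and $\|f(\cdot+y)-f(\cdot-y)\|_2\le2y\|f'\|_2$. Since $\int_0^\infty y\,dy/\sinh(y/2)=\pi^2$, we obtain
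$$\|\Pi\sigma k\|\le\pi\|f'\|_2=\frac{\pi^2}{2L}.$$
Substituting in (4) completes the proof. ∎

### 4.2 The finite register

*The kernel is concentrated within distance $w$ of the origin, and $w$ is much smaller than $n$. At interior times the race therefore looks like the infinite line. The remaining tests involve only a small part of Alice's register.*

Let $E$ be the projector onto the $4w$ positions with $r<2w$ or $r\ge n-2w$.

**Lemma 9.**

1. $\langle r|\rho|r\rangle=1/n$ for every $r$.
2. For $t\in J$ we have $n\|u_t\|^2=\frac12+O(\eta)$, and both $\|P\hat u_t\|^2$ and $\|\bar P\hat v_t\|^2$ are at most $\frac12+\frac{\pi^4}{8L^2}+O(\eta)$.
3. For $s\notin J$ we have $\|(\mathbb I-E)\hat v_s\|=O(\eta)$.

*Proof.* Let $k_n(x)=\sum_{m\in\mathbb Z}k(x+mn)$, and let $\nu$ be the norm of $k_n$ over one period. Expanding $a=\mathcal Fk$ and summing over the frequencies gives
$$k_n(x)=\frac{\sqrt{2\pi}}n\sum_{0\le j<n/2}a(\theta_j)e^{i\theta_jx},\qquad\text{so}\qquad\psi(r,s)=\frac{k_n(s-r+\frac12)}{\nu\sqrt n}.$$
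Every row of $\psi$ runs through one period, which proves part 1.

Let $\kappa$ be the restriction of $k$ to $|x|<w$, and let $\kappa_n$ be its $n$-periodic extension. Lemma 8(2) gives $\|k-\kappa\|\le e^L/w\le\eta$.

To compare $k_n$ with $k$, cut $k$ into the blocks $|x-mn|<n/2$. On block $m\ne0$ we have $|x|\ge(|m|-\frac12)n$. By the Cauchy–Schwarz inequality and Lemma 8(2), the norms of these blocks sum to at most
$$\frac{e^L}n\Big(\sum_{m\ne0}\big(|m|-\tfrac12\big)^{-2}\Big)^{1/2}=\frac{\pi e^L}{n}.$$
Consequently, over one period,
$$\|k_n-\kappa_n\|=O(\eta),\qquad\nu=1+O(\eta).\tag{5}$$

Let $t\in J$. If we replace $k_n$ by $\kappa_n$, the nonzero entries of row $t$ and of column $t$ do not wrap around the ends of the register. By (5) and the symmetry $k(-x)=\overline{k(x)}$, each of $\sqrt n\,u_t$ and $\sqrt n\,\bar v_t$ is therefore within $O(\eta)$ of a translate $z\in\mathbb C^n$ of $\kappa_+$. This translate satisfies
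$$\|z\|^2=\tfrac12+O(\eta),\qquad\|Pz\|^2=\frac{2\pi}n\sum_{0\le j<n/2}|\mathcal F\kappa_+(\theta_j)|^2 .$$
The last expression is a Riemann sum for $\int_0^\pi|\mathcal F\kappa_+|^2=\|\Pi\kappa_+\|^2$. The integrand has total variation at most $2\|\mathcal F\kappa_+\|_2\|(\mathcal F\kappa_+)'\|_2\le2w$, so the error is at most $4\pi w/n$. Thus $\|Pz\|^2=\|\Pi k_+\|^2+O(\eta)$. Part 2 now follows from Lemma 8(3), since $\|\bar Pv\|=\|P\bar v\|$.

For part 3, if $s\ge n-w$ then $Ev_s=v_s$. Suppose that $s<w$. Replacing $k_n$ by $\kappa_n$ changes $\nu\sqrt n\,v_s$ by $O(\eta)$. The resulting vector is supported on positions in $[s+1-w,s+w]$ modulo $n$, so it is fixed by $E$. Its entries at positions $s+1,\dots,s+w$ already have norm $2^{-1/2}-O(\eta)$. Normalising gives the claim. ∎

### 4.3 Proof of Theorem 1

Put $\beta=\frac12+\frac{\pi^4}{8L^2}$. Lemmas 7 and 9 give $P_A^*\le\beta+O(\eta)$.

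For Bob we bound (3). Its first sum is $2w/n\le2\eta$. Each $\rho_s$ is supported on $\bar V$, so the terms with $s\in J$ contribute at most $\beta+O(\eta)$ in total. For $s\notin J$, splitting $\hat v_s$ with $E$ gives
$$\langle\hat v_s|\rho_s|\hat v_s\rangle\le2\operatorname{Tr}(E\rho_s)+O(\eta^2)\operatorname{Tr}\rho_s .$$
These terms sum to at most $8w/n+O(\eta^2)$. Hence $P_B^*\le\beta+O(\eta)$.

By Lemma 9(2), $p=\frac12+O(\eta)$. Let $p_*=\max(p,1-p)$. After step 1, the player whose honest winning probability is $p_*$ concedes with probability $1-1/(2p_*)=O(\eta)$, and announces whether they have done so. On a concession, both players output the bit preferred by the other player. The honest coin is now exactly fair, and the cheating probabilities grow by at most $O(\eta)$.

The bias is thus at most $\frac{\pi^4}{8L^2}+O(L^{-3})$. Take $L=\pi^2/\sqrt{8\epsilon}+C$. Then
$$\frac{\pi^4}{8L^2}\le\epsilon\Big(1-\frac CL\Big)\le\epsilon-\frac{C\pi^4}{8L^3},$$
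so a sufficiently large absolute constant $C$ makes the bias at most $\epsilon$. The protocol sends $q=L/\ln2+O(\log L)$ qubits and at most $2n+1=O(L^6e^L)$ classical bits. ∎

# Part II. The Lower Bound

## 5 A Canonical Form

Fix a protocol with bias at most $\epsilon$ that transmits $Q$ qubits, and put $d=2^Q$. We assume throughout that $\epsilon$ is below a sufficiently small absolute constant.

### 5.1 Reduction to one quantum message

Let Alice begin by sending halves of $Q$ EPR pairs, and replace every later quantum message by teleportation [BBC+93]. This increases neither cheating probability. Indeed, the honest player uses these qubits only for Bell measurements with outgoing qubits and for Pauli corrections on incoming ones. A cheater in the original protocol can keep both halves of the pairs, or of the state they would substitute for them, and perform these operations personally.

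We also let the players announce their outputs at the end, once both are fixed.

The classical transcripts now form a finite tree. Each internal node $h$ belongs to the player who speaks next, and has a child $hj$ for each possible message $j$. Let $\mathcal A$, $\mathcal B$ and $\mathcal L$ be the sets of Alice's nodes, Bob's nodes and leaves, and let $o$ be the root. For $b\in\{0,1\}$, let $S_b$ be the set of leaves at which both players announce $b$.

### 5.2 Flows

For $d\times d$ matrices write $\operatorname{tr}=\frac1d\operatorname{Tr}$ and $\langle F,G\rangle=\operatorname{tr}(FG)$.

**Definition 10 (Families and flows).** An *Alice family* assigns a matrix $F_h$ to each node, with $F_{hj}=F_h$ whenever $h\in\mathcal B$. Its *defect* at $h\in\mathcal A$ is $\partial F_h=F_h-\sum_jF_{hj}$. An *Alice flow* is a positive semidefinite Alice family whose defects all vanish. *Bob families* and *Bob flows* are defined by exchanging the players.

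For an Alice family $F$ and a Bob family $G$, telescoping over the tree gives
$$\langle F_o,G_o\rangle-\sum_{h\in\mathcal L}\langle F_h,G_h\rangle=\sum_{h\in\mathcal A}\langle\partial F_h,G_h\rangle+\sum_{h\in\mathcal B}\langle F_h,\partial G_h\rangle .\tag{6}$$

*The next lemma is Kitaev's dual certificate [Kit03, Moc07], written entirely on the qubits that were initially shared.*

**Lemma 11.** Let $\alpha=\frac12+2\epsilon$. There are positive definite Alice flows $A,X$ and Bob flows $B,Y$ such that

1. $A_o=B_o=\mathbb I$, $\ \operatorname{tr}X_o=\alpha$ and $Y_o=\alpha\mathbb I$;
2. $X_h\ge A_h$ for $h\in S_1$, and $Y_h\ge B_h$ for $h\in S_0$;
3. $\sum_{h\in S_b}\langle A_h,B_h\rangle\ge\frac12-\epsilon$ for $b=0,1$.

*Proof.* Let $A_h$ be the effect, on Alice's halves of the pairs, of the event that she sends her messages in $h$ when given Bob's messages in $h$. Let $B_h$ be the transpose of the corresponding effect for Bob. These are flows with root value $\mathbb I$, and an honest run reaches $h$ with probability $\langle A_h,B_h\rangle$.

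A cheating Bob can realise any Bob flow $B'$ with $B'_o=\mathbb I$, by successive measurements. A cheating Alice can realise any Alice flow $A'$ with $\operatorname{tr}A'_o=1$, because she also chooses the initial state. The node $h$ is then reached with probability $\langle A_h,B'_h\rangle$ or $\langle A'_h,B_h\rangle$, respectively. The two semidefinite programs
$$\max_{B'}\sum_{h\in S_1}\langle A_h,B'_h\rangle,\qquad\max_{A'}\sum_{h\in S_0}\langle A'_h,B_h\rangle$$
therefore have value at most $\frac12+\epsilon$. Uniformly random messages make both strictly feasible, so strong duality holds and the dual optima are attained.

The dual of the first program minimises $\operatorname{tr}X_o$ over matrices $X_h\ge0$ subject to
$$X_h\ge\sum_jX_{hj}\ \ (h\in\mathcal A),\qquad X_h\ge X_{hj}\ \ (h\in\mathcal B),\qquad X_h\ge A_h\ \ (h\in S_1).$$
The dual of the second is symmetric, except that it minimises $y$ subject to $Y_o\le y\mathbb I$. Increase the root values until $\operatorname{tr}X_o=\frac12+\epsilon$ and $Y_o=(\frac12+\epsilon)\mathbb I$. Then push all slack down towards the leaves, which makes $X$ and $Y$ flows.

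Finally, let $U$ be the Alice flow with $U_o=\mathbb I$ that splits equally at each of her nodes. Replace $A$ by $(1-\epsilon)A+\epsilon U$ and $X$ by $X+\epsilon U$, and treat Bob's flows likewise. All four flows become positive definite and satisfy conditions 1 and 2. Each sum in condition 3 is at least $\frac12(1-\epsilon)^2\ge\frac12-\epsilon$. ∎

For a function $g$ on $(0,\infty)$, define the Alice family
$$g^A_h=A_h^{1/2}\,g\big(A_h^{-1/2}X_hA_h^{-1/2}\big)\,A_h^{1/2},$$
and define the Bob family $g^B$ in the same way from $B$ and $Y$. The map $g\mapsto g^A$ is linear and preserves inequalities between functions. On $S_1$, it suffices that the inequality holds on $[1,\infty)$. If $g$ is affine, then $g^A$ has no defects. The same statements hold for $g^B$, with $S_0$ in place of $S_1$.

Let $p_z(x)=x/(z+x)$, and write $\Delta_h(z)$ and $\Delta'_h(z)$ for the defects of $p_z^A$ and $p_z^B$. For real $\lambda>0$ we have $p^A_{\lambda,h}=A_h:(X_h/\lambda)$. Hence (1) gives
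$$\Delta_h(\lambda)\ge0,\qquad\Delta'_h(\lambda)\ge0 .$$

## 6 Few Qubits Force a Large Bias

### 6.1 Concentration

*This subsection is Miller's concentration argument [Mil20] in our notation. When the bias is small, Alice's defects at parameter $\lambda$ are paired almost entirely with eigenvalues of Bob's certificate near $\lambda+1$.*

Let $\ell_\lambda$ be the tangent to $p_\lambda$ at $\lambda+1$, and let $t_\lambda=\ell_\lambda-p_\lambda$. Explicitly,
$$\ell_\lambda(y)=\frac{(\lambda+1)^2+\lambda y}{(2\lambda+1)^2},\qquad t_\lambda(y)=\frac{\lambda\,(y-\lambda-1)^2}{(2\lambda+1)^2(\lambda+y)}\ge0 .$$
Define
$$m(\lambda)=\sum_{h\in\mathcal A}\langle\Delta_h(\lambda),B_h\rangle,\qquad D(\lambda)=\sum_{h\in\mathcal A}\langle\Delta_h(\lambda),t^B_{\lambda,h}\rangle .$$

**Lemma 12.** There is an absolute constant $C_0>0$ such that $D(\lambda)\le C_0\epsilon$ and $\frac1{40}\le m(\lambda)\le1$ for all $\lambda\in[1,2]$.

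*Proof.* We drop the subscript $\lambda$. Set
$$\Psi(x,y)=\ell(x)p(y)+p(x)t(y),\qquad\Psi_h=\langle\ell^A_h,p^B_h\rangle+\langle p^A_h,t^B_h\rangle .$$
Apply (6) to both terms of $\Psi_h$, using $\partial\ell^A=0$ and $\partial t^B=-\Delta'$. This gives
$$\Psi_o-\sum_{h\in\mathcal L}\Psi_h=D+\sum_{h\in\mathcal B}\langle t^A_h,\Delta'_h\rangle\ge D .$$
At the root, $\Psi_o=\Psi(\alpha,\alpha)-t(\alpha)\gamma$, where $\gamma=p(\alpha)-\operatorname{tr}p(X_o)$. Concavity of $p$ gives $\gamma\ge0$.

At every leaf, $\Psi_h\ge0$. On $S_0$ we have $p^B_h\ge p(1)B_h$ and $\ell^A_h\ge\ell(0)A_h$, so
$$\Psi_h\ge p(1)\ell(0)\langle A_h,B_h\rangle.$$
The same bound holds on $S_1$, because we can also write $\Psi_h=\langle p^A_h,\ell^B_h\rangle+\langle t^A_h,p^B_h\rangle$. A direct calculation gives
$$p(1)\ell(0)=\frac{\lambda+1}{(2\lambda+1)^2}=\Psi(\tfrac12,\tfrac12).$$
By Lemma 11(3), it follows that
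$$D+t(\alpha)\gamma\le\Psi(\alpha,\alpha)-(1-2\epsilon)\Psi(\tfrac12,\tfrac12)=O(\epsilon),$$
uniformly for $\lambda\in[1,2]$. Since $t(\alpha)$ is bounded below by a positive constant, both $D$ and $\gamma$ are $O(\epsilon)$.

By (6),
$$m=p(\alpha)-\gamma-\sum_{h\in\mathcal L}\langle p^A_h,B_h\rangle\le1.$$
For a lower bound, use $p(x)\le x$ for all $x>0$, and $p(x)\le x-(1-p(1))$ for $x\ge1$. As $\sum_{\mathcal L}\langle X_h,B_h\rangle=\alpha$, these give
$$\sum_{h\in\mathcal L}\langle p^A_h,B_h\rangle\le\alpha-(1-p(1))(\tfrac12-\epsilon)=\tfrac12p(1)+O(\epsilon).$$
Hence
$$m\ge p(\tfrac12)-\tfrac12p(1)-O(\epsilon)=\frac1{(2\lambda+1)(2\lambda+2)}-O(\epsilon)\ge\frac1{40}.\qquad∎$$

### 6.2 A regularised window

*We want an operator that separates Bob's eigenvalues near $2$ from the rest. An ordinary spectral window can change violently at every message when $B_h$ is ill conditioned. Adding $(\operatorname{tr}B_h)\mathbb I$ to $B_h$ prevents this, at a cost polynomial in $d$.*

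Put $\tau=160C_0\epsilon$ and define
$$\tilde B_h=B_h+(\operatorname{tr}B_h)\mathbb I,\qquad W_h=\tilde B_h:\big(t^B_{1,h}/\tau\big),\qquad\phi(z)=\sum_{h\in\mathcal A}\langle\Delta_h(z),W_h\rangle .$$
Here $\tilde B$ is a Bob flow with $\tilde B_o=2\mathbb I$, and $W$ is a Bob family. The function $\phi$ is rational, and all its poles lie on the negative real axis.

**Lemma 13 (Sharp variation).** We have $0\le\phi(\lambda)\le2$ for all $\lambda>0$. Moreover, $\phi(1+\delta)-\phi(1)\ge\frac1{80}$ for some positive $\delta=O(\sqrt\epsilon)$.

*Proof.* Since $0\le W_h\le\tilde B_h$, identity (6) gives $0\le\phi(\lambda)\le\langle p^A_{\lambda,o},\tilde B_o\rangle\le2$. Since $W_h\le t^B_{1,h}/\tau$, we have $\phi(1)\le D(1)/\tau\le\frac1{160}$.

Let $0<\delta\le1$ and $\lambda=1+\delta$. We claim that
$$\max(t_1(y),t_\lambda(y))\ge\delta^2/600\qquad\text{for all }y>0.$$
If $y>4$, then $t_1(y)\ge4/45$. If $y\le4$, then $t_\mu(y)\ge(y-\mu-1)^2/150$ for every $\mu\in[1,2]$, and $y$ is at distance at least $\delta/2$ from one of $2$ and $2+\delta$. This proves the claim.

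Let $\chi=t_1/(\tau+t_1)$. Considering the two cases of the maximum separately gives
$$1-\chi\le\frac{600}{\delta^2}(\tau+t_\lambda).$$
Monotonicity of the parallel sum gives $W_h\ge B_h:(t^B_{1,h}/\tau)=\chi^B_h$. By Lemma 12,
$$\phi(\lambda)\ge m(\lambda)-\frac{600}{\delta^2}\big(\tau m(\lambda)+D(\lambda)\big)\ge\frac1{40}-\frac{600\cdot161\,C_0\epsilon}{\delta^2}.$$
Choose $\delta^2=160\cdot600\cdot161\,C_0\epsilon$, which is at most $1$ for small $\epsilon$. Then $\phi(1+\delta)\ge\frac3{160}$. ∎

**Lemma 14 (Bounded continuation).** For $\operatorname{Re}z\ge0$ we have $|\phi(z)|\le M:=8+8d^3/\tau$.

*Proof.* For such $z$ we have $|p_z(x)|\le1$ for all $x>0$. Thus $p^A_{z,h}=A_h^{1/2}KA_h^{1/2}$ with $\|K\|\le1$, and
$$|\langle p^A_{z,h},G\rangle|\le\langle A_h,G\rangle\qquad\text{for every }G\ge0.\tag{7}$$
By (6),
$$\phi(z)=\langle p^A_{z,o},W_o\rangle-\sum_{h\in\mathcal L}\langle p^A_{z,h},W_h\rangle-\sum_{h\in\mathcal B}\langle p^A_{z,h},\partial W_h\rangle .\tag{8}$$
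By (7) and $W_h\le\tilde B_h$, each of the first two terms has modulus at most $2$.

Let $h\in\mathcal B$. Since $\sum_jt^B_{1,hj}=t^B_{1,h}+\Delta'_h(1)$, inequalities (1) and (2) give
$$\sum_jW_{hj}\le\tilde B_h:\frac{t^B_{1,h}+\Delta'_h(1)}\tau\le W_h+N_h ,$$
where
$$N_h=\frac1\tau\,C_h\Delta'_h(1)C_h^\dagger,\qquad C_h=\tilde B_h\big(\tilde B_h+t^B_{1,h}/\tau\big)^{-1}.$$
The eigenvalues of $\tilde B_h$ lie between $\operatorname{tr}B_h$ and $(d+1)\operatorname{tr}B_h$. Hence $\|C_h\|\le d+1\le2d$, and
$$\langle A_h,N_h\rangle\le\operatorname{tr}A_h\,\|N_h\|\le\frac{4d^3}\tau\operatorname{tr}A_h\,\operatorname{tr}\Delta'_h(1).$$
Apply (6) to the Alice flow $(\operatorname{tr}A_h)\mathbb I$ and the Bob family $p_1^B$. This gives $\sum_{\mathcal B}\operatorname{tr}A_h\operatorname{tr}\Delta'_h(1)\le p_1(\alpha)\le1$, and so
$$\sum_{h\in\mathcal B}\langle A_h,N_h\rangle\le4d^3/\tau .$$

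Now $\partial W_h=(\partial W_h+N_h)-N_h$ is a difference of positive matrices. By (7), the last term of (8) has modulus at most
$$\sum_{h\in\mathcal B}\langle A_h,\partial W_h\rangle+2\sum_{h\in\mathcal B}\langle A_h,N_h\rangle .$$
By (6), the first of these sums is at most $\langle A_o,W_o\rangle\le2$. Altogether, $|\phi(z)|\le6+8d^3/\tau\le M$. ∎

The bound $M$ does not depend on the size or depth of the tree.

### 6.3 Proof of Theorem 2

Apply Fact 5 to $\zeta\mapsto\phi(e^\zeta)$, on the strip $0\le\operatorname{Im}\zeta\le\pi/2$ and on its mirror image. Lemmas 13 and 14 give
$$|\phi(z)|\le2M^{\frac2\pi|\arg z|}\qquad(\operatorname{Re}z>0).$$
Let $\lambda\in[1,2]$ and $R=1/\ln M$. Since $M\ge8$, we have $R\le\frac12$. On the disc of radius $R$ about $\lambda$ we have $|\arg z|\le\arcsin R\le\pi R/2$, and therefore $|\phi(z)|\le2e$. Cauchy's estimate gives $|\phi'(\lambda)|\le2e\ln M$.

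By Lemma 13,
$$\frac1{80}\le2e\,\delta\ln M,\qquad\text{so}\qquad\ln M=\Omega(1/\sqrt\epsilon).$$
On the other hand, $\ln M\le3Q\ln2+\ln(1/\epsilon)+O(1)$. For sufficiently small $\epsilon$, these two bounds force $Q=\Omega(1/\sqrt\epsilon)$. ∎

## 7 Conclusion

In the first part we constructed WCF protocols of arbitrarily small bias from one entangled state, two Fourier transforms and rank-one tests. They send exponentially fewer qubits than earlier protocols. In the second part we showed that their quantum communication is optimal up to a constant factor. The number of classical messages remains exponential, which Miller's theorem shows to be unavoidable.

Three questions remain open.

1. *The constant.* The race sends about $5.03/\sqrt\epsilon$ qubits. We have not optimised the constant in Theorem 2, and it is far smaller.
2. *Memory.* Our players store $\Theta(1/\sqrt\epsilon)$ qubits, whereas those of [ACG+16, QG26] store $O(\log(1/\epsilon))$. We do not know whether logarithmic memory is compatible with polynomial quantum communication.
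3. *Noise.* We assumed exact operations. The quantum channel is used only once, but the registers must stay coherent throughout the race. The effect of storage errors on the bias remains to be quantified.
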